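\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmi}{Theorem}
\newtheorem{cori}[thmi]{Corollary}
\newtheorem{ques}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\scl}{scl}
\DeclareMathOperator{\Alt}{Alt}
\newcommand{\Orth}{\mathcal{O}}

\title[Acylindrical actions of CAT(0) groups]{A CAT(0) group with no universal acylindrical action and no spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An acylindrical action on a hyperbolic space is universal if it makes loxodromic every element that is loxodromic in some such action. Hierarchically hyperbolic groups have universal actions, and it has been an open problem whether CAT(0) groups do. We construct a compact non-positively curved square complex whose fundamental group has none, even after passing to a subgroup of finite index. The same group has Morse elements of arbitrarily small positive stable commutator length, so CAT(0) groups need not have a spectral gap. Both results come from a quantitative criterion, for square complexes, that resembles the orthogonal projection dichotomy of Russell, Spriano, and Tran.
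\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Much of what is known about the mapping class group is proved using its acylindrical action on the curve graph, in which all pseudo-Anosov elements are loxodromic. For a general group $G$, the role of the pseudo-Anosov elements is played by the \emph{generalized loxodromic} elements: those that are loxodromic in at least one acylindrical action of $G$ on a hyperbolic space. An acylindrical action is \emph{universal} if all of these elements are loxodromic in it.

Osin asked whether every finitely generated group has a universal acylindrical action \cite{Osin}. Abbott showed that Dunwoody's inaccessible group does not \cite{Abbott}, and Abbott--Balasubramanya--Osin found finitely presented groups that fail to have a largest acylindrical action \cite{ABO}. The results for groups of non-positive curvature have pointed the other way. Abbott--Behrstock--Durham constructed universal actions for all hierarchically hyperbolic groups, a class containing the compact special groups \cite{ABD}. Petyt--Spriano--Zalloum showed that every CAT(0) group acts on a hyperbolic space, the curtain model, with all of its rank-one elements loxodromic; this action satisfies a non-uniform version of acylindricity \cite{PSZ}. Whether CAT(0) groups have universal acylindrical actions has remained open, even for cocompactly cubulated groups (see \cite{ABD,Genevois,PSZ} for discussion).\\

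\noindent\textbf{Universal actions.} Our main result is a negative answer, in dimension two.

\begin{thmi}[No universal acylindrical action]\label{intro:universal}
There is a compact non-positively curved square complex whose fundamental group $G$ contains generalized loxodromic elements $g_1,g_2,\dots$ with the following property. In any acylindrical action of a finite index subgroup of $G$ on a hyperbolic space, only finitely many of the $g_N$ have a loxodromic power.
\end{thmi}

\begin{cori}\label{intro:largest}
No finite index subgroup of $G$ has a universal acylindrical action or a largest acylindrical action. Moreover, given finitely many acylindrical actions of $G$ on hyperbolic spaces, some generalized loxodromic element is elliptic in all of them.
\end{cori}

The closest earlier result is due to Shepherd, who constructed a cocompactly cubulated group whose action on the contact graph is not acylindrical \cite{Shepherd}. That theorem concerns one particular action and leaves open the possibility of a better one. Theorem~\ref{intro:universal} applies to all actions. For instance, it shows that the non-uniform acylindricity of the curtain model cannot in general be made uniform.\\

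\noindent\textbf{Stable commutator length.} A group has a \emph{spectral gap} if the positive values of its stable commutator length are bounded away from zero. Hyperbolic groups \cite{CF}, mapping class groups \cite{BBF}, right-angled Artin groups \cite{FFT,Heuer}, and closed $3$--manifold groups \cite{CH} all have one. Some finitely presented groups do not, such as a central extension of Thompson's group $T$ (see \cite{Calegari}). As far as we know, no CAT(0) example has been given.

\begin{thmi}[No spectral gap]\label{intro:scl}
The group $G$ of Theorem~\ref{intro:universal} has finite abelianization, and for every $N\geq 1$,
\[\frac{1}{12(N+3)}\leq \scl(g_N)\leq \frac{1}{2N}.\]
In particular, the values of $\scl$ on $G$ are dense in $[0,\infty)$.\\
\end{thmi}

\noindent\textbf{The threshold in the orthogonal dichotomy.} A related result is the description of Morse (or strongly quasiconvex) subsets of hierarchically hyperbolic spaces by Russell--Spriano--Tran \cite{RST}. They prove that such a subset obeys an \emph{orthogonal projection dichotomy}: once its extent in one factor of a product region passes a threshold, it must cover the orthogonal factor. For a Morse axis, this says that no sufficiently long segment has an unbounded orthogonal factor.

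We study how long ``sufficiently long'' has to be, measured in periods of the axis. In a square complex with horizontal and vertical edges, the orthogonal factor of a horizontal path is the tree of vertical paths that span a rectangle with it. The \emph{threshold} $\tau(g)$ of a horizontal element $g$ is the largest $j$ for which $g^j$ has an infinite orthogonal factor (Definition~\ref{defn:threshold}).

\begin{thmi}[The dichotomy in square complexes]\label{intro:dichotomy}
Let $X$ be a finite, one-vertex, non-positively curved VH complex, and let $g\in\pi_1X$ be a non-trivial, cyclically reduced, horizontal word. The following are equivalent:
\begin{enumerate}
\item $g$ is Morse.
\item $\tau(g)<\infty$.
\item $g$ is generalized loxodromic.
\end{enumerate}
When they hold, there is a homogeneous quasimorphism $\phi$ of defect at most $6$ with $\phi(g)=1/(\tau(g)+3)$.
\end{thmi}

The equivalence of (1) and (3) is known for all cubulated groups; see \cite{Genevois}. The threshold is useful because it is quantitative, and because it can be prescribed.

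\begin{thmi}[Every threshold occurs]\label{intro:construction}
There is a finite, one-vertex, non-positively curved VH complex $X$ such that $G=\pi_1X$ is generated by two Burger--Mozes subgroups $\Gamma_1,\Gamma_2$ and has the following property. For each $N\geq1$, there is a cyclically reduced horizontal word $g_N$ with $\tau(g_N)=N$ and
\[g_N^{\,j}\in\Gamma_1\Gamma_2\Gamma_1\qquad\text{for all }1\leq j\leq N.\]
\end{thmi}

Thus $N$ periods of the axis of $g_N$ can be bypassed along a chain of three product regions, although the axis as a whole is Morse. The dichotomy forces each product region to have bounded image in any acylindrical action, so the translation lengths of the $g_N$ tend to zero.

Several ingredients come from earlier work. Translation lengths tending to zero are the obstruction used in \cite{Abbott}. Attaching extra squares to an irreducible complete square complex, in order to produce rectangles of unbounded size, is the idea behind \cite{Shepherd}, which builds on Wise's anti-tori \cite{Wise}. The relation between small commutator length and long products that collapse into vertex groups is studied in \cite{CH}. The new step is to use the density theorem of Burger--Mozes to choose the axis so that the collapse lasts for exactly $N$ periods.

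\subsection{Open questions}
Our construction uses the non-discreteness of the projections of a Burger--Mozes group in an essential way. It is natural to ask if a separability hypothesis rules out this behavior.

\begin{ques}
Does every residually finite CAT(0) group have a universal acylindrical action? Does it have a spectral gap?
\end{ques}

Theorem~\ref{intro:scl} determines $\scl(g_N)$ only up to a bounded factor, and our methods say nothing about the following.

\begin{ques}
Is stable commutator length rational on cocompactly cubulated groups?
\end{ques}

\subsection{Outline of the paper}
Section~\ref{sec:background} states the results that we quote and sets up notation for square complexes. In Section~\ref{sec:dichotomy}, we apply the orthogonal dichotomy to product subgroups and prove Theorem~\ref{intro:dichotomy}. Section~\ref{sec:construction} builds the complex and proves Theorem~\ref{intro:construction}. We deduce Theorem~\ref{intro:universal}, Corollary~\ref{intro:largest}, and Theorem~\ref{intro:scl} in Section~\ref{sec:applications}.

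\section{Background}\label{sec:background}

\subsection{Acylindrical actions and Morse elements}
Hyperbolic spaces are assumed to be geodesic, and actions are by isometries. An action on $Y$ is \emph{acylindrical} if for each $\epsilon\geq0$ there are $R,M$ such that, whenever $d(x,y)\geq R$, at most $M$ elements move both $x$ and $y$ by at most $\epsilon$. This property passes to subgroups. The \emph{translation length} of $g$ is $\|g\|_Y=\lim_n d(y,g^ny)/n$, and $g$ is \emph{loxodromic} if $\|g\|_Y>0$. Note that $j\|g\|_Y\leq d(y,g^jy)$ for all $y\in Y$ and $j\geq 1$.

A subset of a space is \emph{Morse} if every $(K,L)$--quasi-geodesic with endpoints in the subset stays in a neighborhood of it whose radius depends only on $K$ and $L$. An infinite order element $g$ of a finitely generated group is \emph{Morse} if $\langle g\rangle$ is undistorted and Morse.

\begin{thm}\label{thm:acyl}
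Let $G$ be a finitely generated group.
\begin{enumerate}
\item\label{item:osin} If $G$ acts acylindrically on a hyperbolic space, then every element is elliptic or loxodromic, and if the orbits are unbounded, then some element is loxodromic \cite[Lemma 2.2]{Bowditch}, \cite[Theorem 1.1]{Osin}.
\item\label{item:bowditch} If $G$ acts acylindrically on a hyperbolic space $Y$, then there is $\epsilon>0$ such that $\|g\|_Y\geq\epsilon$ for every loxodromic element $g$ \cite[Lemma 2.2]{Bowditch}.
\item\label{item:sisto} Generalized loxodromic elements of $G$ are Morse \cite{Sisto}.
\item\label{item:tree} Suppose $G$ acts on a simplicial tree and $g$ is hyperbolic. If some segment of the axis of $g$ has finite pointwise stabilizer, then $g$ is generalized loxodromic \cite[Corollary 4.3]{MO}, \cite[Theorem 1.4]{Osin}.
\end{enumerate}
\end{thm}

A cobounded acylindrical action on a hyperbolic space is \emph{largest} if it admits a coarsely equivariant, coarsely Lipschitz map to every other such action \cite{ABO}. Every generalized loxodromic element is loxodromic in some cobounded acylindrical action \cite[Theorem 1.4]{Osin}, so a largest action is universal.

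\subsection{Quasimorphisms}
The \emph{defect} of a function $\phi\colon G\to\mathbb R$ is $D(\phi)=\sup_{x,y}|\phi(xy)-\phi(x)-\phi(y)|$, and $\phi$ is a \emph{quasimorphism} if its defect is finite. It is \emph{homogeneous} if $\phi(x^n)=n\phi(x)$ for all $n\in\mathbb Z$, in which case it is constant on conjugacy classes. The homogenization $x\mapsto\lim_n\psi(x^n)/n$ of a quasimorphism $\psi$ is a homogeneous quasimorphism of defect at most $2D(\psi)$; see \cite[Chapter 2]{Calegari}.

For $g\in[G,G]$, the \emph{stable commutator length} $\scl(g)$ is the limit of $\mathrm{cl}(g^n)/n$, where $\mathrm{cl}$ is the word length with respect to the set of commutators. If $G$ has finite abelianization, the rule $\scl(g^n)=n\scl(g)$ extends $\scl$ to all of $G$.

\begin{thm}[Bavard duality; \cite{Bavard}]\label{thm:bavard}
If $G$ has finite abelianization, then $\scl(g)=\sup_\phi |\phi(g)|/2D(\phi)$, where $\phi$ ranges over the non-zero homogeneous quasimorphisms.
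\end{thm}

\subsection{VH complexes}
By a \emph{one-vertex VH complex} we mean a finite square complex $X$ with one vertex whose edges are divided into non-empty sets of \emph{horizontal} and \emph{vertical} edges, with the two types alternating around each square. A \emph{letter} is an edge with either orientation. Each square gives a relation $ef=f'e'$, where $e,e'$ are horizontal letters and $f,f'$ are vertical letters, and this relation can be written in four such ways, one for each corner.

The link of the vertex is bipartite. Hence $X$ is non-positively curved exactly when each pair $(e,f)$ occurs at no more than one corner. We call $X$ \emph{complete} if each pair occurs at exactly one corner.

Assume that $X$ is non-positively curved and let $G=\pi_1X$. Then $G$ is torsion-free, and its Cayley graph is the $1$--skeleton of the CAT(0) complex $\widetilde X$. The horizontal and vertical roses are locally convex, so they generate free subgroups $E$ and $F$ of $G$. We identify elements of $E$ and $F$ with reduced words, and these words label geodesics in $\widetilde X$. The next lemma is standard.

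\begin{lem}[Rectangles]\label{lem:rectangle}
If $h,h'\in E$ and $f,f'\in F$ satisfy $hf=f'h'$, then the corresponding loop in $\widetilde X$ bounds an $|h|\times|f|$ grid of squares. The $1$--skeleton of this grid is isometrically embedded, and the grid is determined by $h$ and $f$.
\end{lem}

\begin{proof}
In a disc diagram of minimal area for the loop, the dual curves are embedded arcs, any two of which cross at most once \cite{Sageev}. Each dual curve meets edges of only one type, and curves of the same type do not cross. No curve has both ends on one side of the loop, because the sides are geodesics. Thus the curves run from $h$ to $h'$ and from $f$ to $f'$, and each curve of the first kind crosses each curve of the second kind once. The diagram is therefore a grid. Its dual curves lie in distinct hyperplanes, so monotone paths in the grid are geodesics. Since a corner belongs to at most one square, $h$ and $f$ determine the grid one square at a time.
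\end{proof}

In the situation of Lemma~\ref{lem:rectangle}, we say that $f$ \emph{passes through} $h$ with \emph{output} $f'$. Looking at subrectangles gives two rules that we use throughout.
\begin{itemize}
\item If $f$ passes through $h$, then so does each prefix of $f$. Its output is the prefix of $f'$ of the same length.
\item If $f$ passes through a reduced product $h_1h_2$, then $f$ passes through $h_2$, and the output passes through $h_1$.
\end{itemize}

The hyperplanes dual to horizontal edges are pairwise disjoint. Let $T$ be their dual tree. Its vertices correspond to the lifts of the vertical rose, so $G$ acts on $T$ and the base vertex $o$ has stabilizer $F$. The action may invert edges; when applying Theorem~\ref{thm:acyl}(\ref{item:tree}), we subdivide first. Reduced horizontal paths project to geodesics of the same length in $T$. In particular, a non-trivial cyclically reduced word $g\in E$ translates by $|g|$ along an axis through $o$.

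\subsection{Burger--Mozes groups}
Let $X$ be a complete one-vertex VH complex with fundamental group $\Gamma$, horizontal subgroup $H$, and vertical subgroup $V$. Then $\widetilde X$ is the product of the Cayley trees of $H$ and $V$, and $\Gamma$ acts on each factor. The stabilizer of the root $1$ of the Cayley tree of $V$ is $H$. We write the action of $w\in H$ on a vertex $v\in V$ as $w\cdot v$. It is given by
\begin{equation}\label{eq:action}
wv=(w\cdot v)\,w'\qquad\text{for some }w'\in H.
\end{equation}
In other words, $w\cdot v$ is the output when $v$ passes through $w$.

Color the edges of the $k$--regular tree with $k$ colors so that all the colors appear at each vertex. An automorphism of the tree induces a permutation of the colors at each vertex. The group $U(\Alt(k))$ consists of the automorphisms for which all of these permutations are even \cite{BMoz1}. For $k\geq4$, it acts transitively on the boundary of the tree.

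\begin{thm}[{\cite[Theorem 6.3]{BMoz2}}]\label{thm:BM}
For every $k$, there is a complete one-vertex VH complex with $m\geq k$ horizontal edges and $n\geq k$ vertical edges whose fundamental group $\Gamma$ has the following properties.
\begin{enumerate}
\item The closures of the images of $\Gamma$ in the automorphism groups of the two trees are $U(\Alt(2m))$ and $U(\Alt(2n))$, for suitable colorings.
\item Every non-trivial normal subgroup of $\Gamma$ has finite index. In particular, $\Gamma$ has finite abelianization.
\end{enumerate}
\end{thm}

We call such a group $\Gamma$ a \emph{Burger--Mozes group}. Property (1) has the following consequence.
\begin{equation}\label{eq:density}
\parbox{0.85\textwidth}{If $\alpha\in U(\Alt(2n))$ fixes the root of the Cayley tree of $V$ and $r\geq0$, then some $w\in H$ agrees with $\alpha$ on all words of length at most $r$.}
\end{equation}

The last result is needed only for the upper bound in Theorem~\ref{intro:scl}.

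\begin{thm}[\cite{BMon1,BMon2}]\label{thm:BMonod}
Let $\Gamma$ be a cocompact lattice in the product of the automorphism groups of two locally finite regular trees. If the closure of each projection of $\Gamma$ acts transitively on the boundary of its tree, then every homogeneous quasimorphism on $\Gamma$ is a homomorphism. In particular, every homogeneous quasimorphism on a Burger--Mozes group is zero.
\end{thm}

\section{The orthogonal dichotomy}\label{sec:dichotomy}

In this section we use the dichotomy for infinite products, and then prove an analogue for the finite rectangles along a horizontal axis.

\subsection{Product subgroups}
By \cite[Theorem 6.3]{RST}, a Morse subset of a hierarchically hyperbolic space with the bounded domain dichotomy is hierarchically quasiconvex and has the orthogonal projection dichotomy. For a product of two unbounded trees, this says the following. If a Morse subset has unbounded projection to one factor, then its projection to the other factor is coarsely onto. If both projections are coarsely onto, then the subset is coarsely dense. Hence \emph{every unbounded Morse subset of a product of two unbounded trees is coarsely dense}. We record a well-known consequence.

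\begin{lem}\label{lem:elliptic}
Let $P$ be a finitely generated group that is quasi-isometric to a product of two unbounded trees. Every acylindrical action of $P$ on a hyperbolic space has bounded orbits.
\end{lem}

\begin{proof}
Otherwise $P$ has a Morse element $p$, by Theorem~\ref{thm:acyl}(\ref{item:osin}) and (\ref{item:sisto}). The dichotomy makes $\langle p\rangle$ coarsely dense, so $P$ is virtually cyclic. This is impossible, since a product of two unbounded trees is not quasi-isometric to a line.
\end{proof}

\subsection{The threshold of a horizontal element}
Fix a non-positively curved one-vertex VH complex $X$, with $G$, $E$, $F$, $T$, and $o$ as in Section~\ref{sec:background}.

\begin{defn}[Orthogonal factor and threshold]\label{defn:threshold}
The \emph{orthogonal factor} of $h\in E$ is the set $\Orth(h)$ of words $f\in F$ that pass through $h$. The \emph{threshold} of a non-trivial cyclically reduced word $g\in E$ is
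\[\tau(g)=\sup\{j\geq0:\Orth(g^j)\text{ is infinite}\}.\]
\end{defn}

Each $\Orth(h)$ is a rooted subtree of the Cayley tree of $F$, and $\Orth(g^{j+1})\subseteq\Orth(g^j)$. The first step in proving Theorem~\ref{intro:dichotomy} is to translate a finite threshold into information about the action on $T$.

\begin{lem}\label{lem:segments}
Suppose $\tau=\tau(g)$ is finite, and let $\ell\subseteq T$ be the axis of $g$, oriented in the direction of translation.
\begin{enumerate}
\item The pointwise stabilizer of any segment of $\ell$ of length at least $(\tau+2)|g|$ is trivial.
\item No element of $G$ carries the segment $\sigma=[o,g^{\tau+3}o]$ into $\ell$ with its orientation reversed.
\end{enumerate}
\end{lem}

\begin{proof}
Let $K=\tau+1$. If $f$ fixes $o$ and $g^{-K}o$, then $f\in F$ and $g^Kf=f'g^K$ for some $f'\in F$. The pointwise stabilizer of $[g^{-K}o,o]$ is therefore contained in the finite set $\Orth(g^K)$. It is trivial because $G$ is torsion-free. Every segment of $\ell$ of length $(K+1)|g|$ contains a $\langle g\rangle$--translate of $[g^{-K}o,o]$, which proves (1).

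For (2), suppose that $x\sigma\subseteq\ell$ with reversed orientation. On a subsegment of $x\sigma$ of length $(\tau+2)|g|$, the element $xgx^{-1}$ agrees with $g^{-1}$. By (1), $xgx^{-1}=g^{-1}$. Thus $x$ preserves $\ell$ and acts on it as a reflection. Now $x^2$ fixes $\ell$ pointwise, so $x^2=1$ by (1). This contradicts the fact that $G$ is torsion-free.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:dichotomy}]
$(1)\implies(2)$: We use the three-sided path from \cite[Section 6.1]{RST}. Suppose $\tau(g)=\infty$. For each $j$, the infinite, locally finite tree $\Orth(g^j)$ contains a word of length $n=j|g|$. By Lemma~\ref{lem:rectangle}, there is an isometrically embedded $n\times n$ grid with one side on the horizontal line in $\widetilde X$ labeled by the powers of $g$. The other three sides form a $(3,0)$--quasi-geodesic with endpoints in $\langle g\rangle$. The far side is separated from the line by $n$ hyperplanes dual to vertical edges. As $n$ is arbitrarily large, $g$ is not Morse.

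$(2)\implies(3)$: Combine Lemma~\ref{lem:segments}(1) with Theorem~\ref{thm:acyl}(\ref{item:tree}).

$(3)\implies(1)$: This is Theorem~\ref{thm:acyl}(\ref{item:sisto}).

It remains to build $\phi$. We use a counting quasimorphism, as in \cite{CF,CFL}. Let $\sigma$ be the oriented segment from Lemma~\ref{lem:segments}. For vertices $p,q\in T$, let $\kappa(p,q)$ be the largest number of $G$--translates of $\sigma$ with disjoint interiors that lie in $[p,q]$ and are oriented from $p$ to $q$. If $r$ is a vertex of $[p,q]$, then at most one translate in such a collection has $r$ in its interior, so
\[0\leq\kappa(p,q)-\kappa(p,r)-\kappa(r,q)\leq1.\]
The function $\lambda(p,q)=\kappa(p,q)-\kappa(q,p)$ is therefore $G$--invariant, antisymmetric, and additive along geodesics up to an error of $1$. Splitting each side of a tripod at its center gives
\[|\lambda(p,q)+\lambda(q,r)+\lambda(r,p)|\leq3\]
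for all vertices $p,q,r$. Hence $\psi(x)=\lambda(o,xo)$ has defect at most $3$, and its homogenization $\phi$ has defect at most $6$.

For $n\geq1$, we have $\kappa(o,g^no)=\lfloor n/(\tau(g)+3)\rfloor$, while $\kappa(g^no,o)=0$ by Lemma~\ref{lem:segments}(2). Thus $\phi(g)=1/(\tau(g)+3)$.
\end{proof}

\section{Elements with prescribed threshold}\label{sec:construction}

We now prove Theorem~\ref{intro:construction}. The complex is made of two Burger--Mozes complexes and three further squares. These squares involve a new horizontal edge $c$, and certain vertical words convert $c$ into an edge of the second complex. Our elements will have the form $cw$, with $w$ in the first Burger--Mozes group. We choose $w$ so that one vertical word can convert $N$ consecutive occurrences of $c$, but no vertical word can convert $N+1$.

\subsection{The complex}
Using Theorem~\ref{thm:BM}, choose a complex $X_1$ with horizontal edge set $A$ and vertical edge set $B$, where $n=|B|\geq6$. Then choose a second such complex $X_2$ with more horizontal edges than $X_1$. Label its horizontal edges by a set $A'$ that properly contains $A$, and label its vertical edges by a new set $Z$. Fix an edge $d\in A'-A$ and three distinct edges $b_1,b_2,b_3\in B$.

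\begin{defn}\label{defn:X}
Let $X$ be obtained by gluing $X_1$ to $X_2$ along the rose on $A$, adding a new horizontal edge $c$, and attaching three squares that give the relations
\[cb_1=b_1c,\qquad cb_2=b_2c,\qquad cb_3=b_3d.\]
\end{defn}

Let $G=\pi_1X$ and $\Gamma_i=\pi_1X_i$. We write $H=\langle A\rangle$, $V=\langle B\rangle$, and $L=\langle A'\rangle$, so that $H,V\leq\Gamma_1$ and $H\leq L\leq\Gamma_2$.

\begin{lem}\label{lem:npc}
The complex $X$ is a non-positively curved one-vertex VH complex. The groups $\Gamma_1$ and $\Gamma_2$ embed in $G$ and generate it.
\end{lem}

\begin{proof}
The pairs $(e,f)$ that occur at corners of squares are as follows.
\begin{itemize}
\item $X_1$ contributes each pair in $A^{\pm1}\times B^{\pm1}$ once.
\item $X_2$ contributes each pair in $(A')^{\pm1}\times Z^{\pm1}$ once.
\item The first two new squares contribute the eight pairs $(c^{\pm1},b_1^{\pm1})$ and $(c^{\pm1},b_2^{\pm1})$.
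\item The third contributes $(c^{\pm1},b_3)$ and $(d^{\pm1},b_3^{-1})$.
\end{itemize}
Since $d\notin A$, no pair is repeated, and $X$ is non-positively curved. The link of each $X_i$ is a full subgraph of the link of $X$. Hence $X_i$ is locally convex and $\pi_1$--injective. Finally, $c=b_3db_3^{-1}$, so $\Gamma_1$ and $\Gamma_2$ generate $G$.
\end{proof}

Define subsets of $V$ by
\[V_0=\langle b_1,b_2\rangle,\qquad C=V_0b_3,\qquad D=V_0\cup C.\]
The set $D$ is closed under taking prefixes. Geometrically, it is the Cayley tree of $V_0$ with one extra leaf attached at each vertex. The words in $C$ are the ones that convert $c$ to $d$:
\begin{equation}\label{eq:convert}
cu=ud\qquad\text{for all }u\in C.
\end{equation}

\begin{lem}[Passing through $c$]\label{lem:passing}
If $u\in V$ passes through $c$, then $u\in D$ and the output is $u$. If $uz$ passes through $c$ for some letter $z\in Z^{\pm1}$, then $u\in C$.
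\end{lem}

\begin{proof}
We build the rectangle one square at a time, using the list in the proof of Lemma~\ref{lem:npc}. The vertical letters that pass through $c$ are $b_1^{\pm1}$, $b_2^{\pm1}$, and $b_3$, and each is its own output. The first four leave the horizontal letter equal to $c$, while $b_3$ changes it to $d$. The only letter of $B^{\pm1}$ that passes through $d$ is $b_3^{-1}$, and this letter cannot follow $b_3$ in a reduced word. Thus $u\in D$. No letter of $Z^{\pm1}$ passes through $c$. So if $uz$ passes, the horizontal letter after $u$ must be $d$, which means $u\in C$.
\end{proof}

\subsection{Choosing the axis}
The next lemma is the only place where we need the projections of a Burger--Mozes group to be large. We regard $V$ as a rooted tree, in which the children of a word are its reduced extensions by one letter.

\begin{lem}\label{lem:program}
For each $N\geq1$, there exist $w\in H$ and $r\geq1$ with the following properties.
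\begin{enumerate}
\item There is $v\in V$ such that $w^i\cdot v\in C$ for all $1\leq i\leq N$.
\item Suppose that $u\in C$, or that $u\in D$ and $|u|>r$. Then $w^i\cdot u\notin D$ for some $1\leq i\leq N$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $r$ with $4\cdot3^{r-1}\geq N$. In the rooted tree $V_0$, any two vertices on the same level have the same number of children. Hence $V_0$ has a root-preserving automorphism $\beta$ that permutes each level in a single cycle. Level $r$ has $4\cdot 3^{r-1}$ vertices, so it contains distinct vertices $u_1,\dots,u_N$ with $\beta(u_i)=u_{i+1}$ for $i<N$.

We claim that some $\alpha\in U(\Alt(2n))$ fixes the root of $V$ and satisfies the following conditions.
\begin{enumerate}
\item[(a)] $\alpha$ agrees with $\beta$ on the words of $V_0$ of length at most $r$.
\item[(b)] $\alpha(u_ib_3)=u_{i+1}b_3$ for $1\leq i<N$.
\item[(c)] $\alpha$ sends every other word of $D$ of length at most $r+1$ outside of $D$.
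\end{enumerate}

We define $\alpha$ level by level. Once $\alpha(u)$ is known, we must choose a bijection from the children of $u$ to the children of $\alpha(u)$. Conditions (a)--(c) restrict this choice only when $u\in V_0$ and $|u|\leq r$. In that case $\alpha(u)=\beta(u)$, and the conditions concern only the children of $u$ that lie in $D$. There are at most five of these. Conditions (a) and (b) prescribe distinct images in $D$ for some of them. The others can be sent to distinct children of $\alpha(u)$ outside $D$, since there are at least $2n-6\geq6$ of those.

At every vertex $u$, at least two children are left unconstrained. Exchanging their images if necessary, we make the permutation of colors at $u$ even. This proves the claim.

By (\ref{eq:density}), some $w\in H$ agrees with $\alpha$ on all words of length at most $r+1$. For $v=w^{-1}\cdot(u_1b_3)$, condition (b) gives $w^i\cdot v=u_ib_3$ for $1\leq i\leq N$. This proves (1).

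For (2), first let $u\in D$ be a word of length at most $r+1$ that is not a word of $V_0$ of length at most $r$. If $u=u_ib_3$ with $i<N$, then $w^{N-i}\cdot u=u_Nb_3$ by (b), and so $w^{N-i+1}\cdot u\notin D$ by (c). In all other cases, $w\cdot u\notin D$ by (c). This covers every word in (2) of length at most $r+1$. If $u\in D$ is longer, apply the same argument to its prefix of length $r+1$. Since $w$ is a rooted automorphism and $D$ is closed under prefixes, $u$ leaves $D$ whenever this prefix does.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:construction}]
Let $X$ be the complex of Definition~\ref{defn:X}; it has the required form by Lemma~\ref{lem:npc}. Fix $N$, take $w$, $r$, and $v$ from Lemma~\ref{lem:program}, and set
\[g=g_N=cw.\]
This horizontal word is cyclically reduced because $w$ does not involve $c$.\\

\noindent\textbf{The first $N$ powers.} Let $v_i=w^i\cdot v$. By (\ref{eq:action}), $wv_{i-1}=v_iw_i$ for some $w_i\in H$. If $1\leq i\leq N$, then $v_i\in C$, so (\ref{eq:convert}) gives
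\[gv_{i-1}=cv_iw_i=v_i\,dw_i.\]
By induction,
\begin{equation}\label{eq:collapse}
g^jv=v_j\,l_j,\qquad\text{where }l_j=(dw_j)\cdots(dw_1)\in L\text{ and }1\leq j\leq N.
\end{equation}
Thus $g^j=v_jl_jv^{-1}\in\Gamma_1\Gamma_2\Gamma_1$.\\

\noindent\textbf{The threshold is at least $N$.} Since $X_2$ is complete, every $f\in\langle Z\rangle$ passes through $l_N$. By (\ref{eq:collapse}), $vf$ then passes through $g^N$. Hence $\Orth(g^N)$ is infinite.\\

\noindent\textbf{The threshold is at most $N$.} Suppose that $f$ passes through $g^{N+1}$, and let $f_0$ be the longest prefix of $f$ that lies in $V$. The word $f_0$ passes through $w$ with output $w\cdot f_0$. This output must pass through $c$, so by Lemma~\ref{lem:passing} it lies in $D$ and is unchanged by doing so. Repeating this for each of the $N+1$ periods, we find that
\[w^i\cdot f_0\in D\qquad\text{for all }1\leq i\leq N+1.\]
Lemma~\ref{lem:program}(2), applied to $u=w\cdot f_0$, now shows that $u\notin C$ and $|u|\leq r$.

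If $f\neq f_0$, then $f$ has a prefix $f_0z$ with $z\in Z^{\pm1}$. Write $wf_0=uw'$ with $w'\in H$. Since $H\leq L$, the letter $z$ passes through $w'$ inside $X_2$, with output some $z'\in Z^{\pm1}$. So the output of $f_0z$ through $w$ is $uz'$. This word must pass through $c$, and Lemma~\ref{lem:passing} gives $u\in C$, a contradiction.

Therefore $f=f_0$ and $|f|=|u|\leq r$. This shows that $\Orth(g^{N+1})$ is finite, and so $\tau(g)=N$.
\end{proof}

\section{Acylindrical actions and commutator length}\label{sec:applications}

For the rest of the paper, $G$, $\Gamma_1$, $\Gamma_2$, and $g_N$ are as in Theorem~\ref{intro:construction}. By Theorem~\ref{intro:dichotomy}, each $g_N$ is Morse and generalized loxodromic.

\begin{proof}[Proof of Theorem~\ref{intro:universal}]
Let a finite index subgroup $G_0\leq G$ act acylindrically on a hyperbolic space $Y$, and fix $y\in Y$. Passing to a further finite index subgroup does not change which elements have a loxodromic power, so we may assume that $G_0$ is normal. Let $k=[G:G_0]$.

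Set $P_i=\Gamma_i\cap G_0$, and choose finite sets $R_i\subseteq\Gamma_i$ with $\Gamma_i=P_iR_i$. Every $G$--conjugate of $P_i$ lies in $G_0$ and is quasi-isometric to a product of two unbounded trees. By Lemma~\ref{lem:elliptic}, each of these conjugates has bounded orbits in $Y$.

Let $N\geq k$ and $j=k\lfloor N/k\rfloor$. By Theorem~\ref{intro:construction}, we can write $g_N^{\,j}=(p_1t_1)(p_2t_2)(p_3t_3)$, where $p_1,p_3\in P_1$, $p_2\in P_2$, $t_1,t_3\in R_1$, and $t_2\in R_2$. Rearranging,
\[g_N^{\,j}=p_1\cdot\bigl(t_1p_2t_1^{-1}\bigr)\cdot\bigl((t_1t_2)p_3(t_1t_2)^{-1}\bigr)\cdot(t_1t_2t_3).\]
The first three factors lie in a fixed finite collection of conjugates of $P_1$ and $P_2$. The last factor lies in a fixed finite set, and it belongs to $G_0$ because $g_N^{\,j}$ and the other factors do. Hence there is a constant $M$, independent of $N$, with $d(y,g_N^{\,j}y)\leq M$. It follows that
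\[\|g_N^k\|_Y\leq\frac{M}{\lfloor N/k\rfloor}.\]
By Theorem~\ref{thm:acyl}(\ref{item:bowditch}), $\|g_N^k\|_Y=0$ for all sufficiently large $N$. For these $N$, no power of $g_N$ is loxodromic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{intro:largest}]
Let $G_0\leq G$ have finite index. Each $g_N$ has a positive power in $G_0$. This power is generalized loxodromic in $G_0$, as we see by restricting an acylindrical action of $G$ in which $g_N$ is loxodromic. By Theorem~\ref{intro:universal}, no acylindrical action of $G_0$ makes all of these powers loxodromic. So $G_0$ has no universal action, and hence no largest one. Given finitely many acylindrical actions of $G$, Theorem~\ref{intro:universal} and Theorem~\ref{thm:acyl}(\ref{item:osin}) show that $g_N$ is elliptic in all of them once $N$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:scl}]
The group $G$ is generated by $\Gamma_1$ and $\Gamma_2$, which have finite abelianization. So $G$ has finite abelianization, and Theorem~\ref{thm:bavard} applies.

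Since $\tau(g_N)=N$, Theorem~\ref{intro:dichotomy} provides a homogeneous quasimorphism of defect at most $6$ that takes the value $1/(N+3)$ on $g_N$. This gives $\scl(g_N)\geq1/(12(N+3))$.

For the upper bound, let $\phi$ be any homogeneous quasimorphism on $G$. By Theorem~\ref{thm:BMonod}, $\phi$ vanishes on $\Gamma_1$ and on $\Gamma_2$. As $g_N^N\in\Gamma_1\Gamma_2\Gamma_1$, this element is conjugate to $\gamma_1\gamma_2$ for some $\gamma_i\in\Gamma_i$. Therefore
\[N|\phi(g_N)|=|\phi(\gamma_1\gamma_2)-\phi(\gamma_1)-\phi(\gamma_2)|\leq D(\phi),\]
and Theorem~\ref{thm:bavard} gives $\scl(g_N)\leq1/(2N)$.

Finally, the values of $\scl$ on the powers of $g_N$ form an arithmetic progression starting at $0$ whose step is positive and at most $1/(2N)$. The union of these progressions is dense in $[0,\infty)$.
\end{proof}

\begin{thebibliography}{BMon02}

\bibitem[Abb16]{Abbott} C.~Abbott. Not all finitely generated groups have universal acylindrical actions. \emph{Proc. Amer. Math. Soc.} 144, 2016.

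\bibitem[ABO19]{ABO} C.~Abbott, S.~Balasubramanya, and D.~Osin. Hyperbolic structures on groups. \emph{Algebr. Geom. Topol.} 19, 2019.

\bibitem[ABD21]{ABD} C.~Abbott, J.~Behrstock, and M.~Durham. Largest acylindrical actions and stability in hierarchically hyperbolic groups. \emph{Trans. Amer. Math. Soc. Ser. B} 8, 2021.

\bibitem[Bav91]{Bavard} C.~Bavard. Longueur stable des commutateurs. \emph{Enseign. Math.} 37, 1991.

\bibitem[BBF16]{BBF} M.~Bestvina, K.~Bromberg, and K.~Fujiwara. Stable commutator length on mapping class groups. \emph{Ann. Inst. Fourier} 66, 2016.

\bibitem[Bow08]{Bowditch} B.~Bowditch. Tight geodesics in the curve complex. \emph{Invent. Math.} 171, 2008.

\bibitem[BMon99]{BMon1} M.~Burger and N.~Monod. Bounded cohomology of lattices in higher rank Lie groups. \emph{J. Eur. Math. Soc.} 1, 1999.

\bibitem[BMon02]{BMon2} M.~Burger and N.~Monod. Continuous bounded cohomology and applications to rigidity theory. \emph{Geom. Funct. Anal.} 12, 2002.

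\bibitem[BM00a]{BMoz1} M.~Burger and S.~Mozes. Groups acting on trees: from local to global structure. \emph{Publ. Math. IH\'ES} 92, 2000.

\bibitem[BM00b]{BMoz2} M.~Burger and S.~Mozes. Lattices in product of trees. \emph{Publ. Math. IH\'ES} 92, 2000.

\bibitem[Cal09]{Calegari} D.~Calegari. \emph{scl}. MSJ Memoirs 20, 2009.

\bibitem[CF10]{CF} D.~Calegari and K.~Fujiwara. Stable commutator length in word-hyperbolic groups. \emph{Groups Geom. Dyn.} 4, 2010.

\bibitem[CH19]{CH} L.~Chen and N.~Heuer. Spectral gap of scl in graphs of groups and $3$--manifolds. arXiv:1910.14146.

\bibitem[CFL16]{CFL} M.~Clay, M.~Forester, and J.~Louwsma. Stable commutator length in Baumslag--Solitar groups and quasimorphisms for tree actions. \emph{Trans. Amer. Math. Soc.} 368, 2016.

\bibitem[FFT19]{FFT} T.~Fern\'os, M.~Forester, and J.~Tao. Effective quasimorphisms on right-angled Artin groups. \emph{Ann. Inst. Fourier} 69, 2019.

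\bibitem[Gen19]{Genevois} A.~Genevois. Hyperbolicities in CAT(0) cube complexes. \emph{Enseign. Math.} 65, 2019.

\bibitem[Heu19]{Heuer} N.~Heuer. Gaps in scl for amalgamated free products and RAAGs. \emph{Geom. Funct. Anal.} 29, 2019.

\bibitem[MO15]{MO} A.~Minasyan and D.~Osin. Acylindrical hyperbolicity of groups acting on trees. \emph{Math. Ann.} 362, 2015.

\bibitem[Osi16]{Osin} D.~Osin. Acylindrically hyperbolic groups. \emph{Trans. Amer. Math. Soc.} 368, 2016.

\bibitem[PSZ24]{PSZ} H.~Petyt, D.~Spriano, and A.~Zalloum. Hyperbolic models for CAT(0) spaces. \emph{Adv. Math.} 450, 2024.

\bibitem[RST23]{RST} J.~Russell, D.~Spriano, and H.~C.~Tran. Convexity in hierarchically hyperbolic spaces. \emph{Algebr. Geom. Topol.} 23, 2023. arXiv:1809.09303.

\bibitem[Sag95]{Sageev} M.~Sageev. Ends of group pairs and non-positively curved cube complexes. \emph{Proc. London Math. Soc.} 71, 1995.

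\bibitem[She25]{Shepherd} S.~Shepherd. A cubulation with no factor system. \emph{Algebr. Geom. Topol.} 25, 2025.

\bibitem[Sis16]{Sisto} A.~Sisto. Quasi-convexity of hyperbolically embedded subgroups. \emph{Math. Z.} 283, 2016.

\bibitem[Wis07]{Wise} D.~Wise. Complete square complexes. \emph{Comment. Math. Helv.} 82, 2007.

\end{thebibliography}

\end{document}
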